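\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\out}{\mathrm{out}}
\newcommand{\home}{\mathrm{home}}

\begin{document}

\title{An $\Omega(\log\log n)$ Lower Bound on the Price of Stability for Undirected
Single Sink Shapley Network Design Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Shapley network design game in which $n$ players connect to a common sink in an
undirected graph, and the users of an edge pay equal parts of its cost.
A long-standing question asks whether some Nash equilibrium always costs at most a constant times
the optimum, that is, whether the price of stability is bounded.
We show that it is not. We construct games whose only Nash equilibrium costs
$\Omega(\log\log n)$ times the optimum. This matches a recent upper bound of Mamageishvili, so the
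price of stability in the single sink case is $\Theta(\log\log n)$.
\end{abstract}

\section{Introduction}

In the Shapley network design game of Anshelevich et al.~\cite{ADKTWR}, each of $n$ players buys a
path between two vertices of a network, and players who use the same edge share its cost evenly.
A designer who proposes a network needs it to be a Nash equilibrium, since otherwise some player
will leave it. The price of stability measures what this requirement costs: it compares the cheapest
equilibrium with the cheapest network.

Anshelevich et al.\ proved that the price of stability is at most the harmonic number $H(n)$ and
that this is tight for directed networks. They left the undirected case open. Most later work
concerns the \emph{single sink} (or \emph{multicast}) case, where all players have the same
destination. When every vertex hosts a player, Fiat et al.~\cite{FKLOS} obtained $O(\log\log n)$,
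Lee and Ligett~\cite{LL} obtained $O(\log\log\log n)$, and Bil\`o, Flammini and
Moscardelli~\cite{BFM} obtained a constant. Freeman, Haney and Panigrahi~\cite{FHP} extended the
constant bound to quasi-bipartite graphs. For arbitrary single sink games, Li~\cite{Li} proved
$O(\log n/\log\log n)$. This stood until Mamageishvili~\cite{Mam} recently proved $O(\log\log n)$,
together with $O((\log\log n)^2)$ for arbitrary source--destination pairs.

The published lower bounds are small constants: $1.862$ for a single sink and $348/155$ in general,
both due to Bil\`o et al.~\cite{BCFM}. Kawase and Makino~\cite{KM} showed that an equilibrium of
minimum potential can cost $\Omega(\sqrt{\log\log n})$ times the optimum. This does not bound the
price of stability, because other equilibria may be cheap.

\medskip
\noindent\textbf{Our results:} We determine the price of stability of undirected single sink games
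up to a constant factor.

\begin{theorem}\label{thm:main}
For every sufficiently large $n$ there is an undirected single sink game with $n$ players that has
exactly one pure Nash equilibrium, and this equilibrium costs at least $\frac{1}{250}\ln\ln n$
times the optimum.
\end{theorem}

By \cite[Theorem 1]{Mam}, in every undirected single sink game an outcome of minimum potential,
which is an equilibrium, costs at most $2\ln H(n)+13$ times the optimum. Hence the price of
stability is $\Theta(\log\log n)$. In particular, the constant bounds of \cite{BFM,FHP} do not
extend to all graphs. The lower bound also applies to arbitrary source--destination pairs.

Three ingredients come from earlier work. The recursive halving of a path follows the lower bound
for online Steiner trees of Imase and Waxman~\cite{IW}. Groups of rapidly decreasing size are used
to make the potential minimizer expensive, in the spirit of \cite{KM}. Players whose outside options
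are graded so that they move one after another appear in the directed example of \cite{ADKTWR}.
Our main work is to eliminate every cheap equilibrium.

\section{Preliminaries}

We are given an undirected graph $G(V,E)$ with costs $c_e>0$, a sink $t$, and players with sources
$s_1,\ldots,s_n$, which need not be distinct. In an \emph{outcome}, each player $i$ chooses a simple
path from $s_i$ to $t$. The \emph{load} $f_e$ is the number of paths containing $e$, and a player
pays $c_e/f_e$ for each edge $e$ of its path. The cost of the outcome is the total cost of the edges
in use, and $|OPT|$ is the least cost of an outcome. An outcome is a \emph{Nash equilibrium} if no
player can pay less by changing only its own path. We sometimes describe a deviation by a walk;
erasing its loops can only make it cheaper.

Let $H(j)=1+\frac12+\cdots+\frac1j$ and $H(0)=0$. When one player moves, the potential
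$\Phi=\sum_e c_eH(f_e)$ changes by exactly the change in that player's payment, so an equilibrium
always exists~\cite{Ros,ADKTWR}. We use $H(j)\le1+\ln j$ and
$\ln\frac{j+1}{i+1}\le H(j)-H(i)\le\ln\frac ji$ for $1\le i\le j$.
The following fact is standard, and we often use it without mention.

\begin{lemma}\label{lem:tree}
In a Nash equilibrium, two paths that meet at a vertex coincide from that vertex on.
\end{lemma}

\begin{proof}
Suppose two players continue from a common vertex along different edge sets $F$ and $F'$.
Each could adopt the continuation of the other. Thus
$\sum_{e\in F\setminus F'}c_e/f_e\le\sum_{e\in F'\setminus F}c_e/(f_e+1)$, and the same holds with
$F$ and $F'$ exchanged. Adding the two inequalities gives a contradiction.
\end{proof}

\section{An $\Omega(\log\log n)$ Lower Bound for the Single Sink Case}

Fix an integer $L$ and put $P=2^{30L}$. All inequalities below are asserted for sufficiently large $L$.

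We first describe a \emph{block}. Its players can be connected by a \emph{spine} of cost $2$, or by
\emph{links} of total cost $\Omega(L)$. We then take very many blocks and add auxiliary players who
are shared by all of them, and whose cost is therefore negligible.

If a spine is in use, a team of these players enters its block one at a time and spreads along the
links, which draws the players of the block onto the links. Opening an unused link is expensive.
It is made worthwhile by other team members, who meanwhile profit from the longer path that is
still in use. Once the spine is abandoned, the last member to have entered prefers to leave. We show
that the team cannot stop anywhere in between. So in equilibrium it is absent and no spine is used.

\subsection{The block}

Consider words over the two letters \emph{near} and \emph{far}. The \emph{age} of a word is the
number of letters \emph{far} at its end. A \emph{node} is a word $z$ of length $|z|<L$ such that the
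ages of its prefixes, including $z$, add up to at most $2L$. The nodes form a binary tree whose root
is the empty word $\emptyset$. Put
\[
r_z=2^{-|z|},\qquad \delta_z=2^{-3-\mathrm{age}(z)}.
\]
Each node has a position $x_z$ and a direction $\sigma_z=\pm1$. The root has position $0$ and
direction $1$. The near child of $z$ has position $x_z+\sigma_zr_z/2$ and direction $-\sigma_z$. The
far child has position $x_z-\sigma_zr_z/2$ and direction $\sigma_z$.

Every vertex of the block has a real coordinate, and an edge costs the distance between the
coordinates of its endpoints. Distinct vertices may have equal coordinates. The \emph{spine} is a
path from coordinate $-1$ to coordinate $1$ that visits, from left to right, a vertex $y_z$ at $x_z$
for each node $z$. The \emph{link} of $z$ is a path $y_z=v_z^3,\ v_z^2,\ v_z^1,\ v_z^0$ with coordinates
\[
x_z,\qquad x_z-\sigma_z\delta_zr_z/2,\qquad x_z+\sigma_zr_z/8,\qquad x_z+\sigma_z(1-2\delta_z)r_z .
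\]
The vertices $v_z^2$ and $v_z^1$ are new. If $z'$ is the far child of $z$ then $v_{z'}^0=v_z^2$, and
if it is the near child then $v_{z'}^0=v_z^1$. The coordinates agree, because $\delta_{z'}=\delta_z/2$
in the first case and $\delta_{z'}=1/8$ in the second. Finally, we merge $v_\emptyset^0$ and the two
endpoints of the spine into one vertex $o$, without changing any cost. The \emph{terminals} are $o$
and the vertices $y_z$.

The edge $v_z^bv_z^{b-1}$ is \emph{segment $b$} of $z$, and $v_z^b$ is its upper endpoint. The three
segments cost
\[
\ell^1_z=(\tfrac78-2\delta_z)r_z,\qquad \ell^2_z=(\tfrac18+\tfrac12\delta_z)r_z,\qquad
\ell^3_z=\tfrac12\delta_zr_z,
\]
which add up to $(1-\delta_z)r_z$. The links form a spanning tree of the block. All edge costs are
positive multiples of $1/P$, their sum is at most $L+2$, and all vertices except $o$ have degree at
most three.

\begin{lemma}\label{lem:links}
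The links have total cost at least $7L/16$.
\end{lemma}

\begin{proof}
In a uniformly random word of length $d<L$, each prefix has expected age less than $1$. By Markov's
inequality, at least half of these words are nodes. Each of them has a link of cost at least
$\frac78 2^{-d}$. Sum over $d=0,\ldots,L-1$.
\end{proof}

The two spine vertices at $x_z\pm r_z$ are the \emph{ends} of $z$. Each is $o$ or the terminal of an
ancestor of $z$. The \emph{near side} of $z$ consists of the spine between $y_z$ and the end at
$x_z+\sigma_zr_z$, together with the links of the near child and its descendants. The \emph{far side}
is defined in the same way. A side meets the rest of the block only at its \emph{boundary vertices}.
These are $y_z$, one end, and, if the corresponding child exists, $v_z^1$ for the near side or
$v_z^2$ for the far side. Each boundary vertex has degree one in the side.

The next lemma says that it is wasteful to avoid a segment. We omit the subscript $z$ when it is clear.

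\begin{lemma}\label{lem:detour}
Fix a node $z$, and put $h_0=0$ and $h_b=(1+\delta)(\ell^1+\cdots+\ell^b)$. On each side of $z$ there
is a function $\varphi$, $1$-Lipschitz for distances within the side, that equals $0$ at the end and
$h_b$ at each boundary vertex $v^b$.

Every path from one of $v^b,\ldots,v^3$ to $o$ that avoids segment $b$ contains a \emph{detour}: a
subpath within one side, from one of $v^b,\ldots,v^3$ to an end or to one of $v^1,\ldots,v^{b-1}$.
Along a detour, $\varphi$ falls from at least $h_b$ to at most $h_{b-1}$.
\end{lemma}

\begin{proof}
By comparing coordinates, the distance within a side from $v^3$, $v^2$ or $v^1$ to the end is at least
$r$, $(1-\delta/2)r$ or $7r/8$, respectively. These are at least
\[
h_3=(1+\delta)(1-\delta)r,\qquad h_2=(1+\delta)(1-\tfrac32\delta)r,\qquad
h_1=(1+\delta)(\tfrac78-2\delta)r .
\]
A path within a side from $v^3$ to $v^1$ or $v^2$ contains segment $1$ of a child. It therefore costs
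at least $\frac{5}{16}r$, while $h_3-h_1=(1+\delta)(\frac18+\delta)r\le\frac{9}{32}r$. So the boundary
values are $1$-Lipschitz. We extend them by $\varphi(v)=\min_w(\varphi(w)+\mathrm{dist}(v,w))$, where
$w$ ranges over the boundary vertices.

For the second statement, follow the path until it first reaches an end or one of
$v^0,\ldots,v^{b-1}$. Then go back to the last of $v^b,\ldots,v^3$ that it visited. The subpath
between these two vertices is not segment $b$, so it lies in one side.
\end{proof}

We place $M_z=2^{\mu_z}$ players, called \emph{residents}, at $y_z$. Here $\mu_\emptyset=2^{20L}$, and
$\mu_{z'}=\delta_z\mu_z/16$ for each child $z'$ of $z$. Let $\lambda_z=\ln M_z$, and let $m_z$ be the
number of residents of proper descendants of $z$. The bound on the sum of the ages gives
$\delta_z\mu_z/16\ge2^{20L-7L-2L}$. Hence
\begin{equation}\label{eq:weights}
\delta_z\ge 1/P,\qquad \lambda_z\le P,\qquad \delta_z\lambda_z\ge2^{11L},\qquad
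\ln(m_z+2)\le\delta_z\lambda_z/16+L .
\end{equation}
The \emph{normal load} of a segment is the number of residents on it when all residents use only links.

\subsection{The game}

A \emph{copy} consists of $T=P^5$ blocks, numbered $1,\ldots,T$, and a hub. The vertex $o$ of each
block is joined to the hub by a \emph{stem} of cost $1$. The hub is joined to $t$ by a \emph{trunk} of
cost $T$. A copy has $n_0\le M_\emptyset^2$ residents.

Number the segments of a block $1,\ldots,A$ so that segments $1,2,3$ of each node are consecutive and
in this order, and ancestors come before descendants. Then $A\le3\cdot2^L$. Let $\ell_a$ be the cost
of segment number $a$. Define
\[
\Lambda=P^{20},\qquad \varepsilon=P^{-5},\qquad \beta=M_\emptyset^{-10},\qquad
\gamma_a=\beta\Lambda^{a-A-2}\quad(0\le a\le A+1),
\]
\[
\alpha=\gamma_{A+1}=\beta/\Lambda,\qquad Z=1/\gamma_0,\qquad D_a=\ell_a/\gamma_a .
\]
We have $H(2Z)\le P$, and
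\begin{equation}\label{eq:flat}
\sum_{1\le a'<a}P\gamma_{a'}+\frac{T+1}{Z}\le\frac{\gamma_a}{10}\qquad(1\le a\le A+1).
\end{equation}
We subdivide all block edges into pieces of cost $\gamma_1$, so that every point named below is a
vertex. The words ``segment'' and ``spine edge'' still refer to the original edges. We also attach to
each vertex $o$ a pendant edge of cost $Z^{10}$, its \emph{twig}. The game contains $R=Z^{17}$ copies,
which have only $t$ in common.

\paragraph{Agents.}
An \emph{agent} is a player whose source is a private vertex. This vertex is joined to certain
non-private vertices, the \emph{options} of the agent, by edges of cost $Z^{14}$ plus an
\emph{offset}. All offsets will be at most $2Z^{10}$ in absolute value. One option is the agent's
\emph{home}, and an agent who uses another option is \emph{away}.

The \emph{price} of a path from an option is what the agent pays after its first edge. Its
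\emph{budget} for an option is the price at which that option would be exactly as expensive as going
home, given the paths of the others. In equilibrium, the price of an agent who is away is at most its
budget, and an agent at home can find no price below its budget. There are three kinds of agents.

\paragraph{The scout.}
There is one \emph{scout}, with home $t$. Its other options are the midpoints of all spine edges in all
blocks. We choose the offsets so that its budget is $1/(4P)$.

\paragraph{The guards.}
For each endpoint of each spine edge of the block, and each $j=1,\ldots,\varepsilon/\alpha$, there is
one \emph{guard}, with home $t$. In every block it has as an option the point of that edge at distance
$j\alpha$ from that endpoint. Its budget is $\alpha(H(j)-\frac14)$. The part of a spine edge within
distance $\varepsilon$ of an endpoint is a \emph{zone}.

\paragraph{The teams.}
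For each block number there is a \emph{team}, which is an ordered list of agents. Each member has, in
every copy, one option called its \emph{post} in the block with that number. The first member of every
team is one and the same agent, the \emph{leader}, who thus has a post in every block. The teams are
otherwise disjoint. The list starts with the leader and $Z-1$ further members, all with home $t$. It
continues as follows for each node $z$, in the order given by the numbering of the segments.
\begin{enumerate}
\item For each segment $a$ of $z$ there are $PD_a$ \emph{enablers} of $a$.
\item For each segment $a$ of $z$ in turn there are $D_a$ \emph{builders} of $a$. The post of the $j$th
builder is the point of the segment at distance $j\gamma_a$ from its lower endpoint.
\item For each segment $a$ of $z$ in turn there is one \emph{lock} of $a$.
\item Last come the \emph{harvesters} of $z$, defined next, in any order.
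\end{enumerate}
All members except the builders are called \emph{counters}. The post of a counter is the free endpoint
of the twig.

The \emph{rim} of $z$ consists of its link and the zones, within its sides, at $y_z$ and at its two
ends. A \emph{site} of $z$ is a point $v$ of a side whose coordinate is a multiple of $\beta$ and whose
distance to the rim is at least $M_z\beta$. Let $d(v)$ be the minimum of this distance and $1/P$. There
is one harvester for each site. Besides its home and posts, it has this site as an option in every
block with its team's number. The harvester belongs to segment $1$ of $z$ if $\varphi(v)\le h_1$, to
segment $2$ if $h_1<\varphi(v)\le h_2$, and to segment $3$ otherwise.

For each team and each segment $a$, say of node $z$, we add a path $t,u_a,u_a'$. Put
\[
\kappa_a=(1-\delta_z/4)\lambda_z\beta/D_a .
\]
The edge $X_a=tu_a$ costs $\kappa_aZ^4$, and the edge $Y_a=u_au_a'$ costs $Z^7$. We place $Z^2$
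ordinary players, called \emph{anchors}, at $u_a$. The enablers and harvesters of $a$ have home $u_a$.
The builders and the lock of $a$ have home $u_a'$. A team has fewer than $2Z$ members. So each member
who leaves $X_a$ raises its price by an amount between $(1-4/Z)\kappa_a$ and $\kappa_a$.

To fix the offsets, define \emph{model $k$} of a team as follows.
\begin{itemize}
\item Members $1,\ldots,k$ are at their posts in one block. They go to $t$ through the twig or the
links, and then the stem and trunk. These are their \emph{model paths}.
\item All other agents are at home, and the residents use no spine edge.
\item The stem and trunk of that block carry one additional, fictitious unit of load.
\end{itemize}
Let $\out_k$ be the price of member $k$ in model $k$, and let $\home_k$ be its price in model $k-1$.
Put $\eta=1/(5Z^2)$. Member $k$ has offset $0$ at its posts and offset $\out_k-\home_k+\eta$ at home.
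Its budget for a post is therefore
\begin{equation}\label{eq:budget}
\out_k+\eta+(\text{current price of its home}-\home_k).
\end{equation}
For a harvester of segment $a$ of $z$, we choose the offset at its site $v$ so that its budget there is
\begin{equation}\label{eq:hbudget}
\beta\Bigl(\ln\frac{d(v)}{\beta}-\lambda_z+\frac{\delta_z\lambda_z}{8}\Bigr)
+(\text{current price of }X_a-\text{price of $X_a$ when just the enablers have left}).
\end{equation}
This completes the game.

\paragraph{Some counts.}
A team has at most $P/\beta$ harvesters, and there are at most $P^{-4}/\alpha$ guards. Call the
residents of one copy, the scout, the guards and the harvesters of one team \emph{light}. There are at
most $2P^{-4}/\alpha$ light players, and at most $2P/\beta$ of them are not guards. The light players
and one team together number at most $2Z$. All agents and anchors, together with the residents of one
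copy, number at most $Z^3$. Moreover,
\begin{equation}\label{eq:kappa}
D_a\ge P/\beta,\qquad \kappa_aP/\beta\le P^3\gamma_a\le\beta/2 .
\end{equation}
Apart from the enablers, at most $D_a+1+P/\beta$ members can leave $X_a$. So the budget
(\ref{eq:hbudget}) is always at most
\begin{equation}\label{eq:hmax}
\beta\Bigl(\ln\frac{d(v)}{\beta}-\frac{\delta_z\lambda_z}{8}+1\Bigr)\le P\beta .
\end{equation}

Suppose the first $j$ builders of $a$ follow their model paths. Then the $j$ steps between their posts
and the lower endpoint carry at least $1,2,\ldots,j$ players, and have price at most $\gamma_aH(j)$.
With (\ref{eq:flat}), this gives $\out_k\le2P\gamma_a$ whenever member $k$ is a builder of $a$.

\subsection{The positions of the agents}

From now on we fix an arbitrary Nash equilibrium.

\begin{lemma}\label{lem:private}
No player enters a private vertex.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tree}, the paths form a tree directed towards $t$. Suppose some tree edge enters a
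private vertex, and choose such an edge with no other such edge upstream of it. Its users are agents,
together with residents of one copy or anchors. So each of them pays at least
$Z^{14}/(2Z^3)$ for it. But every non-private vertex has a path to $t$ of cost at most $2Z^{10}$ that
avoids private vertices, and taking it is an improvement.
\end{proof}

\begin{lemma}\label{lem:order}
The following hold, where (b)--(d) apply to each team and each segment $a$.
\begin{enumerate}
\item[(a)] At most one twig is used. Its users form an initial part of the list of counters of one team.
\item[(b)] The builders of $a$ who are away form an initial part of the list of builders of $a$. If the
lock of $a$ is away, then all of them are away.
\item[(c)] If no enabler of $a$ is away, then the builders and harvesters of $a$ are at home.
\item[(d)] If the lock of $a$ is at home, the last builder of $a$ who is away has price at most
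$2P^3\gamma_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let the last counter on a twig be the $j$th counter of its team. Its budget is at most
$Z^{10}/j+2Z^7$, which is less than $Z^{10}/(j-1)$ if $j>1$. So the twig has $j$ users, and these are
the first $j$ counters. In particular, the leader is on every twig that is used.

(b) One unit of load changes the price of $Y_a$ by at least $Z^5/4$. The other terms in a builder's
comparison of price and budget total at most $2Z^4$. Suppose the lock is at home, and the last builder
who is away has a predecessor at home. That builder would find $Y_a$ more heavily loaded than in the
model, so it would return. Suppose instead that the lock is away and some builder is at home. The first
such builder finds $Y_a$ less loaded than in the model, so it would leave.

(c) By (a), neither the lock nor a harvester of $a$ is on a twig. So at most $2D_a$ members have left
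$X_a$. In the situations against which (\ref{eq:budget}) and (\ref{eq:hbudget}) are measured, at least
$PD_a$ have left. Hence $X_a$ is now cheaper by at least $(P-2)D_a\kappa_a/2\ge P\beta$. This makes the
budget (\ref{eq:hbudget}) negative. By (b), the last builder who is away finds $Y_a$ loaded as in the
model, so its budget would be negative too.

(d) This builder finds $Y_a$ loaded as in the model, and only harvesters can have left $X_a$ in
addition to those who have left in the model. By (\ref{eq:budget}) and (\ref{eq:kappa}), its budget is
at most $2P\gamma_a+\eta+P^3\gamma_a$.
\end{proof}

Our goal is to show that no twig is used. Until the end of Section~\ref{sec:noactive}, we suppose that
one is, and call its block \emph{active}. By Lemma~\ref{lem:order}, all members outside the
corresponding team are at home, so ``member'' now refers to this team.

A member is \emph{in place} if it follows its model path in the active block. Let $k\ge1$ be the largest
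number such that members $1,\ldots,k$ are in place. A segment is \emph{built} if all its builders are in
place. Let $a^*$ be the first segment that is not built, with $a^*=A+1$ if there is none.

In the active block, call $o$ and the vertices of segments $1,\ldots,a^*-1$ \emph{flat}. Every path
through a flat vertex continues along links, the stem and the trunk. If $k\ge Z$, then by
(\ref{eq:flat}) this continuation has price at most $\gamma_{a^*}/10$. Note that $k\ge Z$ as soon as any
builder is away, by Lemma~\ref{lem:order}(a) and (c).

\begin{lemma}\label{lem:builders}
Every builder who is away is in the active block. Every builder of $a^*$ who is away is in place.
\end{lemma}

\begin{proof}
We use induction on $a\ge a^*$. The light players and the builders of segments after $a$ number at most
$B=3/(\Lambda\gamma_a)$. By induction, the trunk of any other copy has load at most
$D_a+B\le2/\gamma_a$. So a builder of $a$ in another copy has price at least $P^5\gamma_a/2$.

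Let $a=a^*$, and suppose builder $j$ is the first one who is away but not in place. By
Lemma~\ref{lem:order}(b), its predecessors are in place. So its model path would have price at most
\begin{equation}\label{eq:forward}
\gamma_a\bigl(H(j)+0.1\bigr).
\end{equation}
It is therefore in the active block. It does not start down the segment, since it would then be in place.

Put $N=D_a-j+1$. The builder takes $N-1$ steps up the segment, and the $i$th step carries at most $i$
players. Indeed, nobody enters this part of the segment from above or below. The only agents with
options on it, other than the builders of $a$, are harvesters of earlier nodes, and these are on the twig
by Lemma~\ref{lem:order}(a) and (c). From the upper endpoint, the builder's path contains a detour by
Lemma~\ref{lem:detour}. The detour costs at least $\ell_a$ and has load at most $N+B$. So the builder's
price is at least
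\[
\gamma_a\Bigl(H(N-1)+\frac{D_a}{N+B}\Bigr).
\]
If $N\le B$, then $D_a/(N+B)\ge\Lambda/(6P)>H(j)+1$. If $N>B$, then $N$ is large, and
\[
H(j)\le H(N-1)+\ln\frac{D_a}{N}+0.1,\qquad
\frac{D_a}{N+B}\ge\frac{D_a}{2N}\ge\ln\frac{D_a}{N}+0.3 .
\]
In both cases the price exceeds (\ref{eq:forward}), a contradiction.

Now let $a>a^*$. By what we just proved, some builder of $a^*$ is at home. So the lock of $a^*$ is at
home, and hence so is the lock of $a$. By Lemma~\ref{lem:order}(d), the last builder $j'$ of $a$ who is
away has price at most $2P^3\gamma_a$, and is therefore in the active block.

Suppose some builder of $a$ is in another copy, and let $j<j'$ be the last one. Builders
$j+1,\ldots,j'$ are in the active block, and those who start downwards precede those who start upwards.
Builder $j$ could enter the active block, walk along the segment to the post of $j'$, and follow $j'$.
The steps on the way would carry at least $1,2,3,\ldots$ players, counted in both directions from one
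step. Its price would be at most $2\gamma_aH(D_a)+2P^3\gamma_a<P^5\gamma_a/2$, a contradiction.
\end{proof}

We say that there is a \emph{leak} if $k\ge Z$ and some resident enters a flat terminal along a spine edge.

\begin{lemma}\label{lem:guards}
\begin{enumerate}
\item[(a)] Every guard and every harvester who is away is in the active block.
\item[(b)] If all builders of segments $a\ge a^*$ are at home, then every guard who is away starts in a
zone at a flat terminal and walks straight to that terminal.
\item[(c)] If there is a leak, then all $\varepsilon/\alpha$ guards of the zone that it crosses before
reaching the terminal are in that zone.
\end{enumerate}
\end{lemma}

\begin{proof}
A guard's budget is at most $P\alpha$. Travelling a distance $1/(2P)$ over edges used only by light
players has price at least $P^3\alpha/4$, so no guard does this. By Lemma~\ref{lem:builders}, this
excludes the stems of inactive blocks, and it also gives (b). The trunk of an inactive copy therefore
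has load at most $2P/\beta$ and price at least $P^4\beta/2$. This exceeds (\ref{eq:hmax}), which
completes (a).

For (c), suppose guards $1,\ldots,j-1$ of the zone are there. They follow the leaking resident. So guard
$j$ can join at a price of at most $\alpha(H(j+1)-1)+\alpha/10<\alpha(H(j)-\frac14)$. It is therefore
not at home, and by (a) it is in the zone.
\end{proof}

The harvesters of $z$ detect whether the residents of $z$ take a detour.

\begin{lemma}\label{lem:harvest}
\begin{enumerate}
\item[(a)] Suppose member $k+1$ is a builder of segment $a$ of $z$, and the residents of $z$ in the
active block avoid this segment. Then at least $(1+\delta_z/2)\ell_a/\beta$ harvesters of $a$ are at
their sites.
\item[(b)] If member $k+1$ is a harvester of $z$, then no harvester of $z$ is at its site.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Here $a=a^*$. All enablers of $z$ are away, and no harvester of $z$ is on the twig. By
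Lemma~\ref{lem:detour}, the $M$ residents of $z$ take a detour that finishes at a flat vertex. If this
vertex is an end of $z$, there is a leak and Lemma~\ref{lem:guards}(c) applies. In either case, from the
point $w$ where the last edge of the detour reaches the rim, one can continue to $t$ at a price of at
most $P\alpha+\alpha/10\le\beta$.

Consider the points $v$ of the detour whose coordinate is a multiple of $\beta$, that lie at least
$2\varepsilon$ after its start, and that lie at a distance $\rho\ge M\beta$ before $w$. Boundary
vertices have degree one in the side, so $d(v)\ge\min(\rho,\varepsilon)$. Hence each such $v$ is a site,
and $\rho/d(v)\le P^6$.

We show by induction on $\rho$ that the harvester of $v$ is at $v$. Suppose those with smaller $\rho$
are at their sites. Then it can follow the detour at a price of at most
\[
\sum_{i=1}^{\rho/\beta-M}\frac{\beta}{M+i}+\frac{M\beta}{M}+\beta
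\le\beta\Bigl(\ln\frac{\rho}{\beta}-\lambda+2\Bigr).
\]
The second term of (\ref{eq:hbudget}) is nonnegative, and $\delta\lambda/8>6\ln P+2$ by
(\ref{eq:weights}). So this price is below its budget. It is therefore not at home, and by
Lemma~\ref{lem:guards}(a) it is at $v$.

Since $\varphi$ is $1$-Lipschitz, it lies strictly between the two levels of segment $a$ at no fewer
than $(1+\delta)\ell_a/\beta-1$ points of the detour with coordinate a multiple of $\beta$. We have
excluded at most $4\varepsilon/\beta+2$ of them. As $\delta\ell_a/2\ge1/(2P^2)>5\varepsilon$, the claim
follows.

(b) The link of $z$ is built. The harvesters of earlier nodes are on the twig. The builders and
harvesters of later nodes are at home, by Lemma~\ref{lem:order}. No path enters a side of $z$ from a
boundary vertex, since these are flat. So, by Lemma~\ref{lem:guards}(b), the sides of $z$ outside the
rim carry only harvesters of $z$ and at most $m+1$ other players, namely residents and the scout.

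Suppose some harvester of $z$ is at its site. Choose one, at $v$, whose path to the rim is longest, and
consider its first $J=d(v)/\beta$ steps of length $\beta$. Since $d(v)\le1/P$, at most one of these
steps starts at a vertex of the original block. Say this happens after $j_0$ steps, and put $j_0=J$ if
it does not happen.

By the choice of $v$, no other harvester passes through $v$. For the same reason, at most $j_0$
harvesters join at that vertex, which has degree at most three. So step $j$ has load at most $m+1+j$ if
$j\le j_0$, and at most $m+1+j+j_0$ otherwise. The price of the harvester is thus at least
\[
\beta\Bigl(\sum_{j=1}^{J}\frac{1}{m+1+j}-\sum_{j>j_0}\frac{j_0}{j^2}\Bigr)
\ge\beta\bigl(\ln J-\ln(m+2)-1\bigr).
\]
By (\ref{eq:weights}) this exceeds the bound (\ref{eq:hmax}) on its budget, a contradiction.
\end{proof}

\subsection{No block is active}\label{sec:noactive}

We now show that member $k+1$ wants to enter the active block or member $k$ wants to leave it.

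If member $k+1$ exists, then it is at home. For a builder this follows from Lemma~\ref{lem:builders},
for a harvester from Lemma~\ref{lem:harvest}(b), and for any other counter from
Lemma~\ref{lem:order}(a). All its predecessors are away. If it is a builder or a lock, then
Lemma~\ref{lem:order}(b) shows that its edge $Y_a$ is loaded as in the model. So its home price is at
least $\home_{k+1}$, and by (\ref{eq:budget}),
\begin{equation}\label{eq:star}
\text{the model path of member $k+1$ in the active block has price greater than }\out_{k+1}.
\end{equation}
If it is a counter, the twig contributes the same amount to both sides of (\ref{eq:star}). Call an agent
\emph{extra} if it is in the active block but is not one of the members $1,\ldots,k$.

\medskip
\noindent\emph{Step 1: if member $k+1$ is a builder of segment $a$ of $z$, then the residents of $z$ use
this segment.}

Suppose not. By Lemma~\ref{lem:harvest}(a), its budget exceeds $\out_{k+1}$ by at least
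\[
(1-4/Z)\,\kappa_a\,(1+\delta/2)\ell_a/\beta=(1-4/Z)(1-\delta/4)(1+\delta/2)\lambda\gamma_a
\ge(1+\delta/8)\lambda\gamma_a .
\]
Let it be the $j$th builder of $a$, and let $f\le2M$ be the normal load of $a$. Its model path has price
at most $\gamma_a(H(j)+0.1)$. On the other hand,
\[
\out_{k+1}\ge\gamma_a\bigl(H(f+j)-H(f)\bigr)\ge\gamma_a\bigl(H(j)-\lambda-2\bigr).
\]
So the price exceeds $\out_{k+1}$ by at most $(\lambda+3)\gamma_a$. This is below the budget, a
contradiction.

It follows that every segment on the model path of member $k$ or $k+1$ is used by the residents of its
own node. Indeed, either the terminal of that node is flat, or Step 1 applies and its residents continue
from a flat vertex.

\medskip
\noindent\emph{Step 2: there is no leak.}

If $k$ is the last member, all terminals are flat and no resident uses the spine. Otherwise, suppose
there is a leak. By Lemma~\ref{lem:guards}(c), there are at least $\varepsilon/\alpha$ extra agents. For
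member $k+1$, the trunk is then no more expensive than in the model, and the stem is cheaper by at least
\[
\frac{\varepsilon/\alpha-1}{(2Z)^2}\ge\frac{\varepsilon\alpha}{5\Lambda^{2A+2}}>\alpha\exp(-2^{10L}).
\]
On a segment of node $z$ on its model path, at least $M_z$ residents are present, and the load falls
short of the model by at most $m_z$. So the price of the segment is at most $1+m_z/M_z$ times its price
in the model. In the model, these segments have total price at most $2P\gamma_A\le\alpha$. By
(\ref{eq:weights}), they are now more expensive by at most
$\alpha\max_z m_z/M_z\le\alpha\exp(-2^{10L})$. This contradicts (\ref{eq:star}).

\medskip
\noindent\emph{Step 3: every segment on the model path of member $k$ or $k+1$ carries at least its
normal load of residents. If one carries more, then member $k+1$ is a builder and its own segment
carries more.}

Let the segment belong to $z$. The ends of $z$ and $v^0$ are flat, so no resident from elsewhere enters
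the link or the sides of $z$. As there is no leak, all $M+m$ residents of $z$ and its descendants leave
through segment $1$. This segment therefore has its normal load.

Suppose segment $2$ lies on one of the two model paths. Then $v^1$ is flat and the residents of $z$ use
segment $2$. Residents of the far side pass through $y_z$ or $v^2$, so they use it too. Its load is thus
at least normal, and it is larger only if a resident of the near side passes through $y_z$.

Suppose segment $3$ lies on one of the two paths. Then it carries the residents of $z$, which make up its
normal load, and every other resident who passes through $y_z$.

So any excess requires a resident who enters $y_z$ along the spine. By Step 2, $y_z$ is then not flat.
Hence member $k+1$ is a builder of $z$, and the excess is also present on its segment.

\medskip
\noindent\emph{Step 4: there is no extra agent, and all the loads in Step 3 are normal.}

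Suppose first that member $k+1$ exists. If there is an extra agent, it replaces the fictitious unit on
the stem and trunk. By Step 3, every edge of the model path of member $k+1$ then has at least its model
load, which contradicts (\ref{eq:star}).

Suppose member $k+1$ is a builder of $a$, and segment $a$ carries more than its normal load. Its first
step is then cheaper than in the model by at least $\gamma_a/(n_0+2)^2$. The stem and trunk lack at most
one unit of load, so they are more expensive by at most $(T+1)/Z^2$. Since $\gamma_a\ge\Lambda/Z$ and
$(n_0+2)^2\le Z$, this also contradicts (\ref{eq:star}).

Now let $k$ be the last member. All residents of the active block use only links, and only the scout and
the guards could be extra. By Lemma~\ref{lem:guards}(b), the guards use no spine outside their zones. So
the scout would travel alone for a distance of at least $1/(2P)-\varepsilon$, which is more than its
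budget. Without the scout, the outermost guard present in a zone, say the $j$th, would have price at
least $\alpha H(j)$. This is also more than its budget.

\medskip
\noindent\emph{Step 5: member $k$ prefers to go home.}

By Step 4 and Lemmas~\ref{lem:builders} and~\ref{lem:guards}(a), the guards and all members after $k$
are at home. So the budget of member $k$ is exactly $\out_k+\eta$. Its twig or its segments are loaded
as in model $k$. The trunk has at most its model load, since only the scout can replace the fictitious
unit. The stem has one unit less than its model load. Hence the price of member $k$ is at least
$\out_k+1/(2Z)^2>\out_k+\eta$.

This contradicts the equilibrium property. We conclude that no twig is used.

\subsection{The cost of the equilibrium}

Since no twig is used, Lemma~\ref{lem:order}(c) shows that all team members are at home. Every stem then
carries only light players, so the guards are at home as well, as in the proof of
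Lemma~\ref{lem:guards}. If the scout were in some block, the leader could enter that block at price
exactly $\out_1$, which is below its budget $\out_1+\eta$. So the scout is at home too.

Suppose a resident of some node $z$ uses a spine edge. By Lemma~\ref{lem:tree}, all $M_z$ residents with
the same source follow the same path. The scout could join them at the midpoint of that edge, at a price
of at most $(L+3+T)/M_z<1/(4P)$. This is a contradiction.

Hence no spine edge is used, and this determines every path. The game thus has exactly one equilibrium
$NASH$. It uses every link of every block, so Lemma~\ref{lem:links} bounds its cost by
\begin{equation}\label{eq:nash}
|NASH|\ge\frac{7L}{16}\,RT .
\end{equation}

For comparison, send all residents along the spines and all agents home. The spines, stems and trunk of a
copy cost $4T$. The private edges used by the agents and the edges $X_a$ and $Y_a$ cost at most
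$3Z^{17}=3R$ in total. Therefore
\begin{equation}\label{eq:opt}
|OPT|\le4RT+3R\le5RT-1 .
\end{equation}

The game has at most $Rn_0+Z^3\le Z^{18}\le e^{18P}$ players. Given a large $n$, choose
$L=\lfloor(\log_2\ln n-5)/30\rfloor$, so that $e^{18P}\le n$. Place the missing players at a new leaf
joined to $t$ by an edge of cost $1$. This affects no other player and adds at most $1$ to the optimum.
From (\ref{eq:nash}) and (\ref{eq:opt}) we obtain
\[
\frac{|NASH|}{|OPT|}\ge\frac{7L}{80}\ge\frac{\ln\ln n}{250}
\]
for all sufficiently large $n$. This proves Theorem~\ref{thm:main}. \qed

\end{document}
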